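\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\reach}{\mathrm{reach}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Optimally Light Euclidean Steiner Spanners in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lightness of a spanner compares its weight with that of a minimum spanning tree, and its sparsity compares its number of edges with the number of input points. Bhore and T\'oth showed that Euclidean Steiner $(1+\eps)$-spanners in $\R^d$ may need lightness $\Omega(\eps^{-d/2})$, and they matched this bound in the plane. For $d\geq 3$, the best upper bound has been $\tilde O(\eps^{-(d+1)/2})$, due to Le and Solomon.

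We close this gap. For every constant $d\geq 2$, every finite set in $\R^d$ has a Steiner $(1+\eps)$-spanner of lightness $O(\eps^{-d/2})$. The same graph has optimal sparsity $O(\eps^{-(d-1)/2})$, which is new even for $d=2$ and disproves a conjecture of Bhore and T\'oth. Without Steiner points, our method gives lightness $O(\eps^{-d})$, removing the logarithmic factor from the previous bound and matching the lower bound. The construction starts from spanners of constant stretch for affinely stretched copies of the input, and completes them with a variant of shallow-light trees.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{geometric graph} has points of $\R^d$ as vertices and line segments as edges. Its \emph{weight} $\|G\|$ is the total Euclidean length of its edges. For a set $S$ of $n$ points in $\R^d$, a \emph{$t$-spanner} is a geometric graph on the vertex set $S$ in which any two points $a,b\in S$ are joined by a path of length at most $t\,\|ab\|$. Its \emph{lightness} is $\|G\|/\|\MST(S)\|$, where $\MST(S)$ is a Euclidean minimum spanning tree, and its \emph{sparsity} is $|E(G)|/n$. See the monograph~\cite{NS07} for background and applications. Throughout the paper $d\geq 2$ is fixed, constants in asymptotic notation depend only on $d$, and $\tilde O$ also hides powers of $\log\eps^{-1}$.

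For constant $t>1$, the greedy $t$-spanner~\cite{ADDJS93} has constant sparsity and constant lightness~\cite{DHN93,DNS95}. For $t=1+\eps$, its lightness was bounded by $\eps^{-O(d)}$ by Rao and Smith~\cite{RS98}, by $O(\eps^{-2d})$ in~\cite{NS07}, and by $O(\eps^{-d}\log\eps^{-1})$ by Le and Solomon~\cite{LS19}. Le and Solomon also found point sets on which every $(1+\eps)$-spanner has lightness $\Omega(\eps^{-d})$ and sparsity $\Omega(\eps^{-(d-1)})$.

\paragraph{Steiner Spanners.}
A \emph{Steiner $t$-spanner} may have vertices outside $S$; short paths are still required only between points of $S$. Le and Solomon~\cite{LS19} discovered that this freedom reduces the sparsity almost quadratically. They obtained lightness $O(\eps^{-1}\log\Delta)$ for planar sets of spread $\Delta$~\cite{LS20}, and lightness $\tilde O(\eps^{-(d+1)/2})$ for all finite sets in dimension $d\geq 3$~\cite{LS23}. Bhore and T\'oth proved the lower bounds $\Omega(\eps^{-d/2})$ for lightness and $\Omega(\eps^{-(d-1)/2})$ for sparsity~\cite{BT21a}, and then constructed Steiner spanners of lightness $O(\eps^{-1})$ in the plane~\cite{BT21b}; see also the journal version~\cite{BT22}. Their planar construction rests on a subdivision into histograms. They asked whether the result extends to higher dimensions.

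\begin{question}[\cite{BT21b}]\label{q:main}
Is lightness $O(\eps^{-d/2})$ attainable by Steiner $(1+\eps)$-spanners for all finite sets in $\R^d$, for each $d\geq 2$?
\end{question}

The gap for $d\geq 3$ is recorded as open in the recent papers~\cite{BKMTWW26,FKT26}. A second problem is whether a Steiner spanner can be light and sparse at once. The construction in~\cite{BT21b} gives no bound on the number of Steiner points, and that paper asks for the best sparsity compatible with lightness $O(\eps^{-1})$ in the plane. In~\cite{BT21a} it is conjectured that the two lower bounds above cannot be attained simultaneously.

\paragraph{Related Previous Work.}
A \emph{shallow-light tree} (\textsf{SLT}) approximates the distances from one source within a factor of $1+\eps$ and has small weight. Every finite set, with any of its points as the source, has an \textsf{SLT} of lightness $O(\eps^{-1})$ without Steiner points~\cite{KRY95}. With Steiner points, lightness $O(\eps^{-1/2})$ suffices; this was shown by Solomon~\cite{Sol15} in the plane, and by Frost, Kokado, and T\'oth~\cite{FKT26} in every dimension. The idea of treating each narrow cone of directions separately, and of joining two \textsf{SLT}s to connect two distant groups of points, is taken from~\cite{BT21a,BT21b}. A linear transformation for each cone was used by Bhore et al.~\cite{BKMTWW26} to construct sparse noncrossing Steiner spanners in the plane.

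\paragraph{Our Contribution.}
We answer Question~\ref{q:main} in the affirmative, and show that optimal lightness costs nothing in sparsity.

\begin{theorem}\label{thm:steiner}
Let $d\geq 2$ and $\eps\in(0,1]$. Every set $S$ of $n$ points in $\R^d$ has a Euclidean Steiner $(1+\eps)$-spanner of weight $O(\eps^{-d/2}\,\|\MST(S)\|)$ with $O(\eps^{-(d-1)/2}\,n)$ edges.
\end{theorem}

Both bounds are tight by~\cite{BT21a}. In particular, the conjecture in~\cite{BT21a} is false, and the answer to the sparsity question in~\cite{BT21b} is $\Theta(\eps^{-1/2})$. A simpler version of the argument settles the problem without Steiner points.

\begin{theorem}\label{thm:plain}
Let $d\geq 2$ and $\eps\in(0,1]$. Every set $S$ of $n$ points in $\R^d$ has a $(1+\eps)$-spanner, without Steiner points, of weight $O(\eps^{-d}\,\|\MST(S)\|)$ with $O(\eps^{-(d-1)}\,n)$ edges.
\end{theorem}

This saves a factor of $\log\eps^{-1}$ over~\cite{LS19}, and matches both lower bounds proved there. Combined with earlier work, the two theorems determine the worst-case lightness for all values of $n$ and $\eps$.

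\begin{corollary}\label{cor:all}
For $n\geq 2$ and $\eps\in(0,1]$, the supremum over all $n$-point sets in $\R^d$ of the optimal lightness of a $(1+\eps)$-spanner is
\[
\Theta\big(\min\{n^2,\ n/\gamma,\ \gamma^{-d}\}\big),
\]
where $\gamma=\sqrt\eps$ if Steiner points are allowed, and $\gamma=\eps$ if they are not.
\end{corollary}

\paragraph{Outline.}
We use $O(\delta^{-(d-1)})$ directions, where $\delta=\Theta(\sqrt\eps)$ for Theorem~\ref{thm:steiner}, and spend weight $O(\|\MST(S)\|/\delta)$ on each. For a direction $u$, we stretch the hyperplane $u^\perp$ by a factor of $1/\delta$ (Section~\ref{sec:pre}) and take a light $1.1$-spanner $H$ of the stretched point set. Consider a pair $a,b$ whose direction is close to $u$. If its path in $H$ has only short edges, then a constant fraction of that path is usable as it is, and the gaps can be filled by induction on the distance. Otherwise the path has a long edge, which pays for a new connection between two cubes around $a$ and $b$. The new connection consists of one edge and two \textsf{SLT}s. In Section~\ref{sec:slt} we construct these trees and prove an inequality that bounds their total weight over all scales. Section~\ref{sec:redux} reduces both theorems to a single direction, Section~\ref{sec:dir} handles that direction, and Section~\ref{sec:all} proves Corollary~\ref{cor:all}.

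\section{Preliminaries}\label{sec:pre}

When we take a union of geometric graphs, we identify vertices at the same location and discard loops and repeated edges. This does not increase the weight, the number of edges, or any distance. We rely on the following classical result, for a single constant value of the stretch.

\begin{lemma}[\cite{DNS95}; see also~\cite{NS07,LS19}]\label{lem:greedy}
Every finite set $X\subset\R^d$ has a $1.1$-spanner, without Steiner points, that has $O(|X|)$ edges and weight $O(\|\MST(X)\|)$.
\end{lemma}

\paragraph{The Stretched Norm.}
Fix a unit vector $u$ and a parameter $\delta\in(0,\frac16]$. Choose orthonormal coordinates $p=(x(p),y(p))\in\R^{d-1}\times\R$ in which $y(p)=\langle p,u\rangle$ is the \emph{height} of $p$. The \emph{stretched coordinates} of $p$ are $(x(p)/\delta,\,y(p))$, and $\|pq\|_*$ denotes the Euclidean distance in these coordinates. Thus
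\[
\|pq\|\leq\|pq\|_*\leq\|pq\|/\delta
\qquad\text{and}\qquad
\|x(q)-x(p)\|\leq\delta\,\|pq\|_* .
\]
In particular, $S$ has a spanning tree of stretched length at most
\[
M:=\|\MST(S)\|/\delta .
\]
Lengths and weights refer to the original norm unless we say otherwise. We write $p\preceq q$ if $\|pq\|_*\leq 2\,(y(q)-y(p))$. By the triangle inequality, $\preceq$ is a partial order.

\paragraph{Excess.}
The \emph{excess} of an ordered pair $(p,q)$ is $\ex(p,q)=\|pq\|-(y(q)-y(p))\geq 0$. The excess of a directed polygonal path is the sum of the excesses of its segments, which equals its length minus its gain in height. Note that $\ex(p,r)\leq\ex(p,q)+\ex(q,r)$.

\begin{lemma}\label{lem:excess}
Let $p,q\in\R^d$ and $h=y(q)-y(p)$. Then $\ex(p,q)\leq 2\|pq\|_*$. Moreover,
\begin{enumerate}\itemsep0pt
\item[(a)] if $h\geq 0$, then $\ex(p,q)\leq\delta\,\|pq\|_*$;
\item[(b)] if $h>0$, then $\ex(p,q)\leq\delta^2\|pq\|_*^2/(2h)$;
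\item[(c)] if $p\preceq q$, then $\ex(p,q)\leq 2\delta^2h$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from $|h|\leq\|pq\|\leq\|pq\|_*$. Put $w=\|x(q)-x(p)\|\leq\delta\|pq\|_*$. Then $\ex(p,q)=\sqrt{h^2+w^2}-h$, which is at most $w$ if $h\geq0$, and at most $w^2/(2h)$ if $h>0$. Claim (c) follows from (b), or is trivial when $p=q$.
\end{proof}

\paragraph{Cells.}
A \emph{cell} of side $\ell=2^j$, $j\in\mathbb Z$, is a set that has the form $\ell\,(v+[0,1)^d)$, $v\in\mathbb Z^d$, in stretched coordinates. We write $\ell(Q)$ for the side of a cell $Q$, and $9Q$ for the block of $9^d$ cells of the same side centered at $Q$. If $p\in Q$, then $9Q$ contains every point at stretched distance at most $4\ell(Q)$ from $p$, and
\begin{equation}\label{eq:block}
\|pq\|_*\leq 5\sqrt d\,\ell(Q)\qquad\text{for all }q\in 9Q .
\end{equation}
For a nonempty finite set $C$, let $\tp(C)$ be its highest point, with ties broken lexicographically.

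\section{Shallow-Light Trees with a Jump}\label{sec:slt}

Our trees follow the geometric progression of slopes in Solomon's \textsf{SLT}~\cite{Sol15}, but they do not reach every input point. Instead, an input point may first \emph{jump} to another input point nearby. In the final spanner the jump will be replaced by a path supplied by induction, so it adds no weight. Section~\ref{ssec:one} constructs a single tree, and Section~\ref{ssec:many} provides the tool for summing the weights of many trees.

\subsection{A Tree for a Single Cell}\label{ssec:one}

Let $K=\lceil\log_2(1/\delta)\rceil$, so that $2^{-K}\leq\delta<2^{1-K}$.

\begin{lemma}\label{lem:tree}
Let $Q$ be a cell of side $\ell$, let $Z\subset 9Q$ be finite and nonempty, and let $n_k$ be the number of cells of side $4^{-k}\ell$ that meet $Z$. There is a geometric tree $T$ with root $r=\tp(Z)+\ell u$, at most $2|Z|$ edges, and weight $O\big(\sum_{k=1}^K 8^{-k}\ell\, n_k\big)$, with the following property. For every $z\in Z$, there is a vertex $z'\in Z$ of $T$ such that both $\ex(z,z')$ and the excess of the path in $T$ from $z'$ to $r$ are $O(\delta^2\ell)$.
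\end{lemma}
\begin{proof}
Let $\mathcal P_0=\{Z\}$, and for $1\leq k\leq K$, let $\mathcal P_k$ be the partition of $Z$ by the cells of side $4^{-k}\ell$. These partitions are nested, and every class of $\mathcal P_k$ has stretched diameter at most $D_k=9\sqrt d\,4^{-k}\ell$. Put $\tau_k=8^{-k}\ell$. For $z\in Z$, let $z_k=\tp(C)$, where $C$ is the class of $z$ in $\mathcal P_k$. We call $z$ \emph{exposed} if $z=z_K$ and
\[
y(z_k)-y(z)\leq\tau_k\qquad\text{for all }0\leq k\leq K .
\]

\step{The jump.}
We show that every $z\in Z$ has an exposed point $z'$ with $\ex(z,z')=O(\delta^2\ell)$. Let $w=z_K$; then $w=w_K$ and $\ex(z,w)\leq 2D_K=O(\delta^2\ell)$. If $w$ is exposed, take $z'=w$. Otherwise, let $k$ be the smallest index with $y(w_k)-y(w)>\tau_k$, and take $z'=w_k$. For $j\geq k$, we have $z'_j=z'$. For $j<k$, we have $z'_j=w_j$, and so $y(z'_j)-y(z')\leq y(w_j)-y(w)\leq\tau_j$. Hence $z'$ is exposed. By Lemma~\ref{lem:excess}(b), $\ex(w,z')\leq\delta^2D_k^2/(2\tau_k)=O(\delta^2\ell)$, and the claim follows.

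\step{Construction.}
For $0\leq k\leq K$ and each class $C\in\mathcal P_k$ that contains an exposed point, create a node at $\tp(C)+\tau_ku$. For $k\geq1$, its parent is the node of the class of $\mathcal P_{k-1}$ that contains $C$. Attach each exposed point, as a leaf, to the node of its class in $\mathcal P_K$. The root is $r$, and the path from an exposed point $z$ to $r$ is $(z,s_K,s_{K-1},\dots,s_0)$, where $s_k=z_k+\tau_ku$.

\step{Stretch analysis.}
The edge $zs_K$ has length $\tau_K$ and excess $0$. Since $z$ is exposed, $\tau_k\leq y(s_k)-y(z)\leq 2\tau_k$ for all $k$. For $k\geq 1$, it follows that
\[
6\tau_k\leq y(s_{k-1})-y(s_k)\leq 15\tau_k .
\]
Also $\|s_ks_{k-1}\|_*\leq D_{k-1}+7\tau_k=O(4^{-k}\ell)$. Lemma~\ref{lem:excess}(b) gives $\ex(s_k,s_{k-1})=O(2^{-k}\delta^2\ell)$. Summing over $k$, the path has excess $O(\delta^2\ell)$.

\step{Lightness and sparsity analysis.}
For $1\leq k\leq K$ we have $\delta^2\leq 4\cdot4^{-k}$, so $\|s_ks_{k-1}\|\leq 15\tau_k+O(2^{-k}\delta^2\ell)=O(\tau_k)$. There are at most $n_k$ such edges, and at most $n_K$ leaf edges. This proves the weight bound. Finally, repeatedly remove a nonroot node that has exactly one child, joining that child directly to the node's parent. By the triangle inequality, neither the weight nor the length of a leaf-to-root path increases. The resulting tree has at most $|Z|$ leaves, hence at most $2|Z|$ edges.
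\end{proof}

\subsection{Counting Cells over All Scales}\label{ssec:many}

For a cell $Q$ and an integer $m\geq1$, let $N_m(Q)$ be the number of cells of side $2^{-m}\ell(Q)$ that lie in $9Q$ and meet $S$. Informally, $2^{-m}\ell(Q)N_m(Q)$ is the length of $S\cap 9Q$ at resolution $2^{-m}\ell(Q)$. The next lemma says that whatever exceeds $O(\ell(Q))$ in this quantity can be charged to a spanning tree, and only $O(m)$ times. The statement is in the spirit of Jones's traveling salesman theorem~\cite{Jon90}. The proof uses the cut-and-replace technique that is standard for local length bounds of minimum Steiner trees; see, e.g.,~\cite{CPT26}.

\begin{lemma}\label{lem:scales}
For every finite set $\A$ of cells, of arbitrary sides, and every integer $m\geq1$,
\[
\sum_{Q\in\A}2^{-m}\ell(Q)\,N_m(Q)=O\Big(mM+\sum_{Q\in\A}\ell(Q)\Big).
\]
\end{lemma}
\begin{proof}
In this proof, all distances and lengths are stretched. For $j\in\mathbb Z$, let $X_j$ consist of the point $\tp(S\cap Q)$ for each cell $Q$ of side $2^j$ that meets $S$. Let $\Phi_j$ be the length of a minimum Steiner tree of $X_j$. Since $X_j\subseteq X_{j-1}\subseteq S$, we have $0\leq\Phi_j\leq\Phi_{j-1}\leq M$. The numbers $\Delta_j=\Phi_{j-m}-\Phi_j$ are therefore nonnegative, and by telescoping, $\sum_j\Delta_j\leq mM$. Let $\A_j$ be the set of cells of side $2^j$ in $\A$. It suffices to prove, for each $j$ with $\A_j\neq\emptyset$, that
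\begin{equation}\label{eq:level}
\lambda\sum_{Q\in\A_j}N_m(Q)=O(\Delta_j+\ell\,|\A_j|),\qquad\text{where }\ell=2^j\text{ and }\lambda=2^{j-m}.
\end{equation}
Let $T$ be a minimum Steiner tree of $X_{j-m}$, viewed as a finite union of segments. Let $g(p)$ be the distance from $p$ to the nearest center of a cell in $\A_j$. For $i\geq0$, put $\rho_i=(6+2i)\sqrt d\,\ell$, and let $\mu_i$ be the length of $T\cap\{g\leq\rho_i\}$.

\step{Lower bound for $\mu_0$.}
Let $N$ be the number of cells of side $\lambda$ that meet $S$ and lie in $\bigcup_{Q\in\A_j}9Q$. Then $\sum_{Q\in\A_j}N_m(Q)\leq 9^dN$. At least $N/2^d$ of these cells have the same parities of integer coordinates, and their points in $X_{j-m}$ are pairwise at least $\lambda$ apart. The open balls of radius $\lambda/2$ around these points are disjoint and lie in $\{g\leq\rho_0\}$. If there are two or more balls, then $T$ has length at least $\lambda/2$ in each. In either case $\lambda N\leq2^d(2\mu_0+\lambda)$. So~\eqref{eq:level} follows once we show that $\mu_0=O(\Delta_j+\ell|\A_j|)$.

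\step{Upper bound for $\mu_0$.}
Let $\nu(\rho)$ be the number of points $p\in T$ with $g(p)=\rho$. It is finite, since a segment meets a sphere at most twice. As $g$ is $1$-Lipschitz, the coarea inequality gives $\int_{\rho_i}^{\rho_{i+1}}\nu(\rho)\,d\rho\leq\mu_{i+1}$. Choose $\rho\in[\rho_i,\rho_{i+1}]$ with $\nu(\rho)\leq\mu_{i+1}/(2\sqrt d\,\ell)$, and put $U=\{g\leq\rho\}$. Let $\mathcal C$ be the set of cells of side $\ell$ whose closures meet $U$; then $|\mathcal C|=O((i+1)^d|\A_j|)$. Modify $T$ as follows.
\begin{enumerate}\itemsep0pt
\item Delete $T\cap U$, except for the points with $g=\rho$.
\item Add the $1$-skeleton of every cell in $\mathcal C$.
\item Join each point of $T\cap\{g=\rho\}$ and each point of $X_j\cap U$ to a corner of the cell of side $\ell$ that contains it. This takes at most $\nu(\rho)+|\mathcal C|$ segments, each of length at most $\sqrt d\,\ell$.
\end{enumerate}
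We claim that $X_j$ lies in one component of the resulting set. Consider the path in $T$ between two points of $X_j$. It meets $U$ in finitely many closed arcs, and the endpoints of these arcs are among the points treated in Step~3. The closed cells of side $\ell$ that meet one such arc have a connected union. Two intersecting closed cells of the same side share a corner, so the $1$-skeletons of these cells also have a connected union. Hence each arc can be rerouted, and the claim follows.

Consequently, for a constant $C_0=C_0(d)$,
\[
\Phi_j\leq\Phi_{j-m}-\mu_i+\tfrac12\mu_{i+1}+C_0(i+1)^d\,\ell\,|\A_j| ,
\]
that is, $\mu_i-\frac12\mu_{i+1}\leq\Delta_j+C_0(i+1)^d\ell|\A_j|$. Multiply by $2^{-i}$ and sum over $i\geq0$. Since $\mu_i\leq M$ for all $i$, the left-hand sides sum to $\mu_0$. We obtain
\[
\mu_0\leq2\Delta_j+C_0\,\ell\,|\A_j|\sum_{i\geq0}2^{-i}(i+1)^d=O(\Delta_j+\ell\,|\A_j|).\qedhere
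\]
\end{proof}

\section{Reduction to a Single Direction}\label{sec:redux}

The directional spanners of~\cite{BT21b} contain a short path for every pair in a given range of directions. We ask for less: a pair may rely on closer pairs, of any direction. This is the form of induction familiar from $\Theta$-graphs; see~\cite{NS07}.

\begin{definition}\label{def:serve}
Let $G$ be a geometric graph whose vertex set contains $S$, and let $a,b\in S$ be distinct. An \emph{$ab$-route} is a polygonal path from $a$ to $b$ in which each segment is either an edge of $G$ or a \emph{jump}, that is, a segment of length less than $\|ab\|$ between two (possibly equal) points of $S$. Its \emph{cost} is its length plus $\eps$ times the total length of its jumps. The graph $G$ \emph{serves} $(a,b)$ if there is an $ab$-route of cost at most $(1+\eps)\|ab\|$.
\end{definition}

A pair $(a,b)$ of distinct points of $S$ is \emph{aligned} with $u$ if $\|ab\|_*\leq1.1\,(y(b)-y(a))$. The following lemma is proved in Section~\ref{sec:dir}.

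\begin{lemma}\label{lem:dir}
There is a constant $c=c(d)\in(0,\frac16]$ with the following property. Let $S\subset\R^d$ be a set of $n$ points, $u$ a unit vector, $\eps\in(0,1]$, and $\delta\in\{c\sqrt\eps,\,c\eps\}$. Then some geometric graph $G_u$ with $O(n)$ edges and weight $O(\|\MST(S)\|/\delta)$ serves all pairs aligned with $u$. For $\delta=c\eps$, the vertex set of $G_u$ can be taken to be $S$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:steiner} and~\ref{thm:plain}]
Let $\delta=c\sqrt\eps$ for Theorem~\ref{thm:steiner}, and $\delta=c\eps$ for Theorem~\ref{thm:plain}. Choose a set $\mathcal U$ of $O(\delta^{-(d-1)})$ unit vectors such that every nonzero vector makes an angle of at most $\delta/3$ with one of them. The graph $G=\bigcup_{u\in\mathcal U}G_u$ has $O(\delta^{-(d-1)}n)$ edges and weight $O(\delta^{-d}\|\MST(S)\|)$.

We show by induction on $\|ab\|$ that $G$ contains an $ab$-path of length at most $(1+\eps)\|ab\|$ for all distinct $a,b\in S$. Let $u\in\mathcal U$ make an angle of at most $\delta/3$ with $b-a$. Since $\tan(\delta/3)\leq0.4\,\delta$, we have $\|ab\|_*\leq\sqrt{1.16}\,(y(b)-y(a))$, so $(a,b)$ is aligned with $u$. Take an $ab$-route of cost at most $(1+\eps)\|ab\|$ for $G_u$. By the induction hypothesis, each jump $pq$ can be replaced by a path in $G$ of length at most $(1+\eps)\|pq\|$. This yields a walk in $G$ whose length is at most the cost of the route.
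\end{proof}

\section{Construction for a Single Direction}\label{sec:dir}

In this section we prove Lemma~\ref{lem:dir}. For both choices of $\delta$, we have $\delta^2\leq\eps/36$. The hidden constants below do not depend on $c$, which is chosen at the end.

Apply Lemma~\ref{lem:greedy} to $S$ in stretched coordinates. We obtain a graph $H$ on $S$ with $O(n)$ edges whose stretched weight, and hence also its weight, is $O(M)$. The graph $G_u$ will contain $H$. For each aligned pair $(a,b)$, write $h=y(b)-y(a)$, so that $0<h\leq\|ab\|$. Fix an $ab$-path $P_{ab}$ in $H$ of stretched length at most $1.1\,\|ab\|_*\leq\frac54h$. We call $(a,b)$ \emph{easy} if every edge of $P_{ab}$ has stretched length at most $h/8$, and \emph{hard} otherwise.

\subsection{Easy Pairs}

The path $P_{ab}$ itself may be too long, because it can move sideways or downward. We extract its rising parts by an argument modeled on the rising sun lemma.

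\begin{lemma}\label{lem:easy}
The graph $H$ serves every easy pair.
\end{lemma}
\begin{proof}
Let $P_{ab}=(p_0,\dots,p_m)$, and define
\[
f_i=y(p_i)-y(a)-\frac12\sum_{j=1}^i\|p_{j-1}p_j\|_* .
\]
Then $f_0=0$, $f_m\geq h-\frac58h=\frac38h$, and $f_i-f_{i-1}\leq\frac12\|p_{i-1}p_i\|_*\leq h/16$. By the triangle inequality,
\begin{equation}\label{eq:mono}
\text{if $i\leq j$ and $f_i\leq f_j$, then $p_i\preceq p_j$ and $y(p_j)-y(p_i)\geq f_j-f_i$.}
\end{equation}

Call an index $i\geq1$ a \emph{record} if $f_i>f_j$ for all $j<i$. The intervals $[f_{i-1},f_i]$ of the records cover $(0,f_m]$: a value $t$ is covered by the first index $i$ with $f_i\geq t$. Choose an inclusion-minimal subfamily that covers $J=[h/16,\,f_m-h/16]$, and note that $|J|\geq h/4$. Each chosen interval meets $J$, and therefore lies in $[0,f_m]$. Order the chosen intervals by their right endpoints, which is also the order of their indices. By minimality, two intervals that are not consecutive in this order are disjoint. Keep those in odd positions or those in even positions, whichever have the greater total length. We obtain records $i_1<\dots<i_q$ with
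\[
f_0\leq f_{i_1-1}<f_{i_1}<f_{i_2-1}<\dots<f_{i_q}\leq f_m
\qquad\text{and}\qquad
\sum_{k=1}^q(f_{i_k}-f_{i_k-1})\geq h/8 .
\]

Consider the polygonal path $(a,p_{i_1-1},p_{i_1},\dots,p_{i_q-1},p_{i_q},b)$. The segments $p_{i_k-1}p_{i_k}$ are edges of $H$, and we use the other segments as jumps. By~\eqref{eq:mono} and Lemma~\ref{lem:excess}(c), every segment has length at most $1+2\delta^2\leq1+\eps/16$ times its gain in height. The edges gain at least $h/8$ in total, so the jumps gain at most $7h/8$. In particular, each jump has length at most $\frac{17}{16}\cdot\frac78h<\|ab\|$. Thus we have an $ab$-route, and its cost is at most $(1+\frac{\eps}{16})(1+\frac{7\eps}8)\,h\leq(1+\eps)\|ab\|$.
\end{proof}

\subsection{From Hard Pairs to Links}

Let $\kappa=100\sqrt d$. For a hard pair $(a,b)$, let $\ell$ be the integer power of two with
\[
\kappa\ell\leq h<2\kappa\ell ,
\]
and let $Q$ and $Q'$ be the cells of side $\ell$ that contain $a$ and $b$, respectively. We call $(Q,Q')$ the \emph{link} of $(a,b)$. Let $\mathcal L$ be the set of all links; many hard pairs may have the same link.

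\begin{lemma}\label{lem:links}
We have $|\mathcal L|=O(n)$ and $\sum_{(Q,Q')\in\mathcal L}\ell(Q)=O(M)$.
\end{lemma}
\begin{proof}
For each link $(Q,Q')$, choose a hard pair $(a,b)$ with this link, and charge the link to an edge $e$ of $P_{ab}$ with $\|e\|_*>h/8$. Then $\kappa\ell/8<\|e\|_*<5\kappa\ell/2$, and both $a$ and $b$ are within stretched distance $5\kappa\ell/2$ of $e$. Given $e$, there are thus $O(1)$ possible values of $\ell$, and $O(1)$ possible cells $Q$ and $Q'$ for each value. So each edge $e$ of $H$ is charged by $O(1)$ links, all of side $O(\|e\|_*)$.
\end{proof}

\begin{lemma}\label{lem:bridge}
Let $(a,b)$ be a hard pair whose link has side $\ell$. If $\|ap\|_*\leq6\sqrt d\,\ell$ and $\|bq\|_*\leq6\sqrt d\,\ell$, then $p\preceq q$, $p\neq q$, $\|pq\|<3\kappa\ell$, and $\ex(p,q)=O(\delta^2h)$.
\end{lemma}
\begin{proof}
Since $6\sqrt d\,\ell\leq0.06\,h$, we have $\|pq\|_*\leq1.22\,h<3\kappa\ell$ and $y(q)-y(p)\geq0.88\,h$. Hence $p\preceq q$ and $p\neq q$, and the last claim follows from Lemma~\ref{lem:excess}(c).
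\end{proof}

\subsection{Links without Steiner Points}

\begin{proof}[Proof of Lemma~\ref{lem:dir} for $\delta=c\eps$]
For each link $(Q,Q')$, add to $H$ the edge between a highest point $a'$ of $S\cap Q$ and a lowest point $b'$ of $S\cap Q'$. Let $G_u$ be the resulting graph. By Lemmas~\ref{lem:links} and~\ref{lem:bridge}, it has $O(n)$ edges and weight $O(M)$.

Easy pairs are served by Lemma~\ref{lem:easy}. For a hard pair $(a,b)$ with link $(Q,Q')$, use the route $(a,a',b',b)$. Each of its two jumps has stretched length at most $\sqrt d\,\ell\leq h/100$ and does not lose height. By Lemmas~\ref{lem:excess}(a) and~\ref{lem:bridge}, the route has excess $O(\delta h)$. Its cost is at most $(1+O(c\eps)+\eps/50)\,h$, which is at most $(1+\eps)\|ab\|$ for a sufficiently small constant $c$.
\end{proof}

\subsection{Links with Steiner Points}

For $\delta=c\sqrt\eps$, we can afford only excess $O(\delta^2h)$, so we attach a tree from Lemma~\ref{lem:tree} to each end of a link. A tree for all of $S\cap Q$ would be light enough, but a point of $S$ could then be used at many scales. To keep the graph sparse, we build the tree on a smaller set.

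Let $\A$ be the set of cells that occur as the first cell of a link. By Lemma~\ref{lem:links}, $|\A|=O(n)$ and $\sum_{Q\in\A}\ell(Q)=O(M)$. For $z\in S$, let
\[
\reach(z)=\min\{y(z')-y(z): z'\in S\setminus\{z\},\ z\preceq z'\},
\]
where $\min\emptyset=\infty$. For $Q\in\A$, define
\[
Z(Q)=\{\tp(S\cap9Q)\}\cup\{z\in S\cap9Q:\reach(z)>\ell(Q)\}.
\]

\begin{lemma}\label{lem:portals}
\emph{(i)} For every $Q\in\A$ and $a\in S\cap Q$, some $z\in Z(Q)$ satisfies $\ex(a,z)=O(\delta^2\ell(Q))$.
\emph{(ii)} $\sum_{Q\in\A}|Z(Q)|=O(n)$.
\end{lemma}
\begin{proof}
(i) Let $\ell=\ell(Q)$ and $w=\tp(S\cap9Q)$. If $y(w)\geq y(a)+\ell$, then $z=w$ works by~\eqref{eq:block} and Lemma~\ref{lem:excess}(b). Otherwise, let $z$ be a highest point of
\[
W=\{p\in S:a\preceq p,\ y(p)\leq y(a)+2\ell\}.
\]
This set contains $a$. It lies within stretched distance $4\ell$ of $a$, so $W\subset9Q$, and therefore $y(z)\leq y(w)<y(a)+\ell$. If $\reach(z)\leq\ell$, then by transitivity $W$ contains a point higher than $z$, a contradiction. Hence $z\in Z(Q)$, and $\ex(a,z)\leq2\delta^2\ell$ by Lemma~\ref{lem:excess}(c).

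(ii) The points $\tp(S\cap9Q)$ contribute at most $|\A|=O(n)$ to the sum. Suppose that $z\in S\cap9Q$ and $\reach(z)>\ell(Q)$. Let $(a,b)$ be a hard pair whose link has first cell $Q$. By~\eqref{eq:block}, Lemma~\ref{lem:bridge} applies with $p=z$ and $q=b$, and it gives $\reach(z)<3\kappa\,\ell(Q)$. For a fixed $z$, the inequalities $\ell(Q)<\reach(z)<3\kappa\,\ell(Q)$ leave $O(1)$ possible sides. For each side, $z\in9Q$ holds for $9^d$ cells $Q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dir} for $\delta=c\sqrt\eps$]
For each $Q\in\A$, let $T^+(Q)$ be the tree that Lemma~\ref{lem:tree} provides for $Z(Q)$, and let $r^+(Q)$ be its root. Symmetrically, for each cell $Q'$ that occurs as the second cell of a link, construct a tree $T^-(Q')$ with root $r^-(Q')$, by using $-u$ in place of $u$ (with the same cells) and exchanging the roles of $a$ and $b$. Let $G_u$ be the union of $H$, all these trees, and the edges $r^+(Q)\,r^-(Q')$ for $(Q,Q')\in\mathcal L$.

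If $(a,b)$ is a hard pair with link $(Q,Q')$ of side $\ell$, then~\eqref{eq:block} gives $\|a\,r^+(Q)\|_*\leq5\sqrt d\,\ell+\ell\leq6\sqrt d\,\ell$, and likewise for $b$ and $r^-(Q')$. By Lemma~\ref{lem:bridge}, the edge $r^+(Q)\,r^-(Q')$ has length $O(\ell)$ and excess $O(\delta^2h)$.

\step{Sparsity analysis.}
The graph $H$ has $O(n)$ edges, there are $O(n)$ links, and the trees have $O(n)$ edges in total by Lemmas~\ref{lem:tree} and~\ref{lem:portals}(ii).

\step{Lightness analysis.}
The graph $H$ and the edges between roots have weight $O(M)$ by Lemma~\ref{lem:links}. In Lemma~\ref{lem:tree} we have $n_k\leq N_{2k}(Q)$, because $Z(Q)\subseteq S\cap9Q$. Applying Lemma~\ref{lem:scales} with $m=2k$, we obtain
\[
\sum_{Q\in\A}\|T^+(Q)\|
=O\bigg(\sum_{k=1}^K2^{-k}\sum_{Q\in\A}4^{-k}\ell(Q)\,N_{2k}(Q)\bigg)
=O\bigg(\sum_{k\geq1}2^{-k}\,kM\bigg)=O(M).
\]
The same bound holds for the trees $T^-(Q')$.

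\step{Stretch analysis.}
Easy pairs are served by Lemma~\ref{lem:easy}. Let $(a,b)$ be a hard pair with link $(Q,Q')$ of side $\ell$. Lemma~\ref{lem:portals}(i) gives a point $z\in Z(Q)$, and Lemma~\ref{lem:tree} applied to $z$ gives a vertex $a'\in S\cap9Q$ of $T^+(Q)$. We have $\ex(a,a')\leq\ex(a,z)+\ex(z,a')=O(\delta^2\ell)$, and the path in $T^+(Q)$ from $a'$ to $r^+(Q)$ has excess $O(\delta^2\ell)$. Symmetrically, there is a vertex $b'\in S\cap9Q'$ of $T^-(Q')$ such that the path from $r^-(Q')$ to $b'$ and the segment from $b'$ to $b$ have excess $O(\delta^2\ell)$.

Our route jumps from $a$ to $a'$, follows $T^+(Q)$ to its root, takes the edge to $r^-(Q')$, follows $T^-(Q')$ to $b'$, and jumps to $b$. Its excess is $O(\delta^2h)$. By~\eqref{eq:block}, each of the two jumps has length at most $5\sqrt d\,\ell\leq h/20$. The cost is therefore at most $(1+O(c^2\eps)+\eps/10)\,h$, which is at most $(1+\eps)\|ab\|$ for a sufficiently small constant $c$.
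\end{proof}

The proofs of Theorems~\ref{thm:steiner} and~\ref{thm:plain} are now complete.

\section{Tight Bounds for Every Number of Points}\label{sec:all}

The lower bound below is the two-grid construction of Bhore and T\'oth~\cite{BT21a,BT22}, which extends an example of Le and Solomon~\cite{LS19}. We repeat their argument because we need it for subsets of the grids.

\begin{proof}[Proof of Corollary~\ref{cor:all}]
\emph{Upper bound.}
The complete graph has lightness at most $n^2$. The union of $n$ \textsf{SLT}s, one from each point, has lightness $O(n/\gamma)$, by the results of~\cite{KRY95} and~\cite{FKT26} quoted in Section~\ref{sec:intro}. The bound $O(\gamma^{-d})$ is given by Theorems~\ref{thm:steiner} and~\ref{thm:plain}.

\step{Lower bound.}
Let $\sigma=C\gamma$ for a large constant $C=C(d)$. If $\sigma>1$, the claimed bound is a constant, and every Steiner spanner has lightness at least $\frac12$. Otherwise, put $m=\min\{\lfloor n/2\rfloor,\lfloor1/\sigma\rfloor^{d-1}\}$. Let $Y$ be a set of $m$ points of $\sigma\mathbb Z^{d-1}\cap[0,1]^{d-1}$ that is connected in the grid graph, and let $S_0=Y\times\{0,1\}$. Then $\|\MST(S_0)\|\leq1+2m\sigma$. We claim that every $(1+2\eps)$-spanner of $S_0$, of the respective type, has weight at least $m^2/2$.

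For $a\in Y\times\{0\}$ and $b\in Y\times\{1\}$, let $v=(b-a)/\|ab\|$. We have $1\leq\|ab\|\leq\sqrt d$, and the last coordinate of $v$ satisfies $v_d\geq1/\sqrt d$. Let $P$ be a shortest $ab$-path in the spanner, and let $\vec e$ be the unit vector along an edge $e$ of $P$, directed from $a$ to $b$. Then
\begin{equation}\label{eq:lb}
\frac12\sum_{e\in P}\|e\|\,\|\vec e-v\|^2=\|P\|-\|ab\|\leq2\eps\|ab\| .
\end{equation}

Suppose that there are no Steiner points. If $P$ has two or more edges, then some edge $e$ does not increase the last coordinate. It satisfies $\|e\|\geq\sigma=C\eps$ and $\|\vec e-v\|^2\geq1/d$, which contradicts~\eqref{eq:lb} for large $C$. So all $m^2$ segments $ab$ are edges.

With Steiner points, call an edge $e$ of $P$ \emph{parallel} to $(a,b)$ if $\|\vec e-v\|\leq3\sqrt\eps$. By~\eqref{eq:lb}, these edges have total length at least $\|ab\|/2\geq\frac12$. Suppose that an edge is parallel to both $(a,b)$ and $(a',b')$. Then $\|v-v'\|\leq6\sqrt\eps$ or $\|v+v'\|\leq6\sqrt\eps$, and the latter is impossible because $v_d+v'_d\geq2/\sqrt d$ and $\sqrt\eps\leq1/C$. As $b-a=v/v_d$, the vectors $b-a$ and $b'-a'$ differ by $O(\sqrt\eps)<\sigma$, so they are equal. If $a\neq a'$, the lines $ab$ and $a'b'$ are then at least $\sigma/\sqrt d$ apart. But each path lies in an ellipsoid with its endpoints as foci, within distance $O(\sqrt\eps)$ of its line, so the two paths are disjoint for large $C$. Hence $(a,b)=(a',b')$, and the claim follows.

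To obtain exactly $n$ points, add $n-2m$ points arbitrarily close to one point of $S_0$. Moving them onto that point turns a $(1+\eps)$-spanner of the new set into a $(1+2\eps)$-spanner of $S_0$, and increases the weight by an arbitrarily small amount. (With Steiner points there is no need to move them.) The lightness is thus $\Omega(m^2/(1+m\sigma))=\Omega(\min\{m^2,m/\gamma\})$. Since $m=\Theta(\min\{n,\gamma^{1-d}\})$ and $\gamma^{2-2d}\geq\gamma^{-d}$, this is the claimed bound.
\end{proof}

\section{Conclusion and Outlook}\label{sec:conclusion}

In every fixed dimension, the worst-case lightness of Euclidean $(1+\eps)$-spanners is $\Theta(\eps^{-d/2})$ with Steiner points and $\Theta(\eps^{-d})$ without them. In both settings a single graph is optimal for lightness and sparsity. The construction is explicit, as minimum Steiner trees appear only in the analysis, but we have not optimized its running time or the dependence of the constants on $d$.

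Theorem~\ref{thm:plain} uses a new graph, and does not decide whether the greedy $(1+\eps)$-spanner itself has lightness $O(\eps^{-d})$. Our graphs may also have many crossings. In the plane, noncrossing Steiner $(1+\eps)$-spanners with $O(\eps^{-3/2}n)$ vertices exist, and this bound is nearly tight~\cite{BKMTWW26}. It would be interesting to know whether it can be combined with lightness $O(\eps^{-1})$.

\end{document}
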